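\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{ttt}[theo]{}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Pb}{\mathbf P}
\newcommand{\calE}{\mathscr E}
\newcommand{\calK}{\mathscr K}
\newcommand{\calM}{\mathscr M}
\newcommand{\calN}{\mathscr N}
\newcommand{\calO}{\mathscr O}
\newcommand{\calS}{\mathscr S}
\newcommand{\calT}{\mathscr T}
\newcommand{\calZ}{\mathscr Z}
\newcommand{\frS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
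\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The Hodge conjecture and real multiplication]{The Hodge conjecture for $K3$ surfaces of Picard rank $16$ with real multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hodge conjecture for all powers of every complex $K3$ surface of Picard rank $16$ that has real multiplication. Hence it holds for the square of every $K3$ surface of Picard rank at least $15$. For each totally real cubic field, we prove it for all powers of the surfaces in infinitely many families of Picard rank $13$ with real multiplication by that field. The Kuga--Satake construction is not used.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a complex elliptic curve or abelian surface. Every endomorphism of the Hodge structure $H^1(A,\bbQ)$ has a multiple that comes from a morphism $A\to A$. For these varieties, complex and real multiplication are therefore geometric phenomena.

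For a projective $K3$ surface $X$, both notions are defined by Hodge theory alone. Let $T\subset H^2(X,\bbQ)$ be the transcendental part. By Yu.\,G.~Zarhin \cite{Za}, $E:=\End(T)$ is a totally real field or a CM field. The surface has \emph{real multiplication} if $E\neq\bbQ$ is totally real. In this case $\dim_ET\geq3$ \cite{Ge}, so the Picard rank is at most~$16$. The Hodge conjecture for $X\times X$ says precisely that the elements of $E$ are induced by algebraic cycles.

A CM field $E$ is spanned by isometries of $T$, and these are algebraic by a theorem of N.~Buskin \cite{Bu}, reproven by D.~Huybrechts \cite{Hu}. A totally real field contains no isometries other than $\pm1$. Thus real multiplication is the case that remains. The lack of cycles has practical consequences. F.~Charles' algorithm for the Picard rank \cite{Ch} assumes their existence, and A.-S.~Elsenhans and J.~Jahnel \cite{EJ} established real multiplication for their examples of Picard rank $16$ by counting points.\medskip

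\noindent
\emph{Earlier results.}\quad
U.~Schlickewei \cite{Sc} proved the conjecture for the squares of double planes branched over six lines, using K.~Paranjape's construction of the Kuga--Satake correspondence \cite{Pa}. S.~Floccari \cite[Theorem~5.11]{Fl} proved it for all powers of $X$ whenever $T$ embeds into the sum of three hyperbolic planes and a negative line, cf.\ also \cite{FF}. In Picard rank $16$, this requires $T$ to contain an isotropic plane, which leaves out infinitely many families for every real quadratic field [Proposition~\ref{forms}.iii)]. M.~Varesco \cite{Va1} and B.~van Geemen and M.~Sch\"utt \cite{GS} treated families with real multiplication by a few particular abelian fields. A proof for all $K3$ surfaces was announced in October 2026 and withdrawn because of an error \cite{OA}. We make no use of it.

\begin{ttt}
{\bf The results.}
We settle the case of Picard rank $16$ completely. Put
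$$Q:=(\bbQ^9,\diag(2,2,-2,-2,-2,-2,-2,-2,-2))\,.$$
\end{ttt}

\begin{theo}\label{main}
{\rm i)} Let $X$ be a complex projective $K3$ surface of Picard rank $16$ that has real multiplication. Then the Hodge conjecture is true for $X^n$, for every $n$.

\noindent
{\rm ii)} The Hodge conjecture is true for the square of every complex projective $K3$ surface of Picard rank at least $15$.

\noindent
{\rm iii)} The conclusion of {\rm i)} holds, too, if $X$ has real multiplication and $T$ is isometric to $Q$. For every totally real cubic field $E$, there are infinitely many pairwise non-isogenous one-dimensional families of such surfaces with $\End(T)=E$.
\end{theo}

The theorem is deduced from the following case of the generalized Hodge conjecture, in which real multiplication does not appear.

\begin{theo}\label{coniveau}
Let $X$ be a complex projective $K3$ surface such that $T$ embeds isometrically into $Q$. This is automatic if the Picard rank is at least $16$. Then $\Lambda^3T\subset H^6(X^3,\bbQ)$ is supported on a closed subvariety of codimension two.
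\end{theo}

We do not obtain the Hodge conjecture for all $K3$ surfaces with real multiplication. Proposition~\ref{reduction} reduces it to the analogue of Theorem~\ref{coniveau} for all lattices and all exterior powers.\medskip

\noindent
\emph{Our approach.}\quad
If $\dim_ET=3$ then $\Lambda^3T$ contains the determinant $\Lambda^3_ET$, which consists of Hodge classes. The role of such classes in the powers of $X$ was pointed out by Varesco \cite{Va2}. Given Theorem~\ref{coniveau}, they are algebraic by the Lefschetz theorem on $(1,1)$-classes, and contracting two of them gives back $E$.

It suffices to prove Theorem~\ref{coniveau} for the double planes $w^2=x_1x_2x_3f(x)$, where $f$ is a cubic. Let $P$ be the rational surface $w^2=p_1p_2p_3(p_1+p_2+p_3)$. We map $X^3\times P$ to a two-dimensional torus by $(x,y,z,p)\mapsto p/xyz$. This step is suggested by the convolution of perverse sheaves on tori, due to O.~Gabber and F.~Loeser \cite{GL}. It exhibits $\Lambda^3T$ inside $H^2$ of a local system $\calK$.

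It turns out that $\calK$ has Hodge numbers $(1,10,1)$ and an even unimodular lattice. So its periods are those of a second family of $K3$ surfaces. The Hodge bundle of that family has so small a degree that the total space is a uniruled fourfold. The same is true for certain quadratic twists of it, and this allows us to link $\calK$ to the second family by an algebraic cycle. All cycles ultimately come from the theorems of A.~Conte and J.\,P.~Murre \cite{CM} and of S.~Bloch and V.~Srinivas \cite{BS} on uniruled fourfolds. Obtaining cycles on fibers from the geometry of a total space is a technique of C.~Voisin \cite{Vo2}, who also studied the corresponding question for $\Lambda^2T$ \cite{Vo1}.

\begin{ttt}
{\bf An application.}
The Mumford--Tate conjecture is known for $K3$ surfaces over number fields \cite{Ta}. For such surfaces, Theorem~\ref{main} therefore holds with the Tate conjecture in place of the Hodge conjecture. Further, the hypothesis in Charles' algorithm is now satisfied whenever the geometric Picard rank is at least $15$.
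\end{ttt}

\noindent
\emph{Conventions.}\quad
We work over $\bbC$. Cycles and cohomology have rational coefficients unless stated otherwise, and Tate twists are omitted. A bar denotes a smooth projective compactification, compatible with the finite group actions and the maps at hand. Bases of families are replaced by dense open subsets when needed.

\section{Hodge classes and coniveau}

\begin{defi}
For $Y$ smooth and projective, let $I^{2j}(Y)\subseteq H^{2j}(Y)$ be the sum of the images of all maps $H^2(Y')\to H^{2j}(Y)$ that are induced by algebraic correspondences from smooth projective varieties $Y'$.
\end{defi}

This is a sub-Hodge structure, and correspondences map such subspaces into each other.

\begin{lem}\label{I}
{\rm i)} Every Hodge class in $I^{2j}(Y)$ is algebraic.

\noindent
{\rm ii)} $I^{2j}(Y)$ consists of the classes that are supported in codimension $j-1$.

\noindent
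{\rm iii)} If $Y$ is a uniruled fourfold then $I^4(Y)=H^4(Y)$.

\noindent
{\rm iv)} In a smooth projective family $(Y_s)$ over an irreducible base, let $V_s\subseteq H^{2j}(Y_s)$ be a sub-local system. If $V_s\subseteq I^{2j}(Y_s)$ for very general $s$ then this holds for all $s$.
\end{lem}

\begin{proof}
i) Polarizable Hodge structures are semisimple. So the class lifts to Hodge classes in degree two, which are algebraic.

ii) A correspondence as in the definition is of dimension $\dim Y-j+1$, and its image in $Y$ is a support. Conversely, a class supported on $Z$ is in the Gysin image of a resolution of $Z$ \cite[III, 8.2.8]{DeH}.

iii) By \cite{BS}, the diagonal is equivalent to a sum of cycles on $D\times Y$ and $Y\times D'$, for divisors $D$ and $D'$. Hence $H^4(Y)$ is spanned by images of $H^4$ and $H^2$ of smooth projective threefolds. Apply the hard Lefschetz theorem to the former.

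iv) The relative Hilbert scheme has countably many components. So, after a base change, there is a flat family of closed subschemes $Z_s$, over a disc around the given point $0$, such that $Z_s$ is a support of $V_s$ for $s\neq0$. The union of the $Z_s$ retracts onto $Z_0$, which therefore carries the homology classes dual to $V_0$.
\end{proof}

\begin{rem}\label{spread}
We shall use a related standard fact. If a global section of $R^{2j}$ of a smooth projective family is algebraic on the very general fiber then it comes from a cycle on the total space. Indeed, spread out over a finite cover and average.
\end{rem}

\begin{prop}\label{reduction}
Let $X$ be a $K3$ surface such that $E=\End(T)$ is totally real, and put $m:=\dim_ET$. If $\Lambda^mT\subseteq I^{2m}(X^m)$ then the Hodge conjecture is true for all powers of $X$.
\end{prop}

\begin{proof}
Write $T_\bbC=\bigoplus_\sigma T_\sigma$, according to the embeddings of $E$. The complexified Hodge group is $\prod_\sigma\SO(T_\sigma)$ \cite[Theorem~2.2.1]{Za}. By classical invariant theory, its invariants in the tensor algebra of $T_\bbC$ are generated, up to permutations of the factors, by the quadratic forms $q_\sigma\in T_\sigma^{\otimes2}$ and by generators $\delta_\sigma\in\Lambda^mT_\sigma$. Lemma~\ref{I}.i) shows that $\delta_\sigma$ is a $\bbC$-linear combination of algebraic classes. Contracting $m-1$ pairs of indices of $\delta_\sigma\otimes\delta_\sigma$ by the intersection form is an algebraic operation. It yields a non-zero multiple of $q_\sigma$. Thus all Hodge classes in all $T^{\otimes n}$ are algebraic. The orthogonal complement of $T$ in $H^*(X)$ is spanned by algebraic classes, so the K\"unneth formula completes the proof.
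\end{proof}

\section{Some background on two families of $K3$ surfaces}

\begin{nota}
Let $G\subset\Pb^2$ be the torus, i.e.\ the complement of the three \emph{sides} $x_k=0$. Their points of intersection are the \emph{vertices}. Products of points are taken coordinate by coordinate.

Let $f$ be a cubic form such that $C:=\{f=0\}$ is smooth and meets the sides in nine distinct points. Let $X_f$ be the $K3$ surface obtained by resolving the twelve nodes of $w^2=x_1x_2x_3f(x)$. Write $T_f\subset H^2(X_f)$ for the anti-invariant part under $w\mapsto-w$. The invariant part has the form $\diag(2,-2,\ldots,-2)$ of rank $13$. By Witt cancellation, $T_f\cong Q$.
\end{nota}

\begin{lem}\label{family}
{\rm i)} For very general $f$, the Hodge structure $\Lambda^3T_f$ is simple of dimension $84$.

\noindent
{\rm ii)} Let $X$ be as in Theorem~\ref{coniveau}. Then, for some $f$, there is an algebraic correspondence mapping $T_f$ onto $T$.
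\end{lem}

\begin{proof}
The surface $X_f$, together with the pull-back of a line, determines $C$ up to translation by $G$ and permutation of the coordinates. By the Torelli theorem, the period map has generic rank $9-2=7$. Its image therefore contains an open subset of the period domain of $Q$. In particular, the generic Hodge group is $\SO(Q)$, which gives i).

For ii), extend the Hodge structure from $T$ to $Q$ by declaring $T^\perp$ to be of type $(1,1)$. Rational points are dense in the real group $\SO(Q)$, and this group is transitive on the period domain. So we may move the period into the open subset above. This gives a Hodge isometry between $T$ and the transcendental part of some $X_f$. It is algebraic by \cite{Bu,Hu}.
\end{proof}

Let $\Lambda$ be the even unimodular lattice of signature $(2,10)$. Consider the vectors $\omega\in\Lambda_\bbC$ such that $\langle\omega,\omega\rangle=0$ and $\|\omega\|^2:=\langle\omega,\overline\omega\rangle>0$.

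\begin{theo}[Looijenga \cite{Lo}, cf.\ \cite{HU}]\label{weier}
There are modular forms $t_k(\omega)$ for the orthogonal group of $\Lambda$, satisfying $t_k(\lambda\omega)=\lambda^{-k}t_k(\omega)$, such that
\begin{equation}\label{eq_W}
\begin{split}
\eta^2=\xi^3&+(t_4s^4+t_{10}s^3+t_{16}s^2+t_{22}s+t_{28})\,\xi\\
&+s^7+t_{12}s^5+t_{18}s^4+t_{24}s^3+t_{30}s^2+t_{36}s+t_{42}
\end{split}
\end{equation}
defines an elliptic $K3$ surface of period $\omega$. That is, the orthogonal complement of the zero section and of the components of the fiber at $s=\infty$ has an isometry to $\Lambda$ that sends the class of $ds\wedge d\xi/\eta$ to $\omega$.
\end{theo}

Modular forms have moderate growth \cite{Mu}. Thus, along any period map from a punctured disc with coordinate $\tau$, there is an $N$ such that
\begin{equation}\label{eq_growth}
|t_k(\omega)|\cdot\|\omega\|^k=O(|\log|\tau||^N)\,.
\end{equation}

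\begin{lem}\label{uniruled}
Substitute arbitrary ternary forms of degree $2k$ for the $t_k$. Then equation~\eqref{eq_W} defines a uniruled fourfold.
\end{lem}

\begin{proof}
It is an irreducible hypersurface of degree $84$ in $\Pb(1,1,1,12,28,42)$. All weights divide $84$, and their sum is $85$. So the general hypersurface of this degree is quasi-smooth with ample anticanonical class $\calO(1)$. It is uniruled by \cite{MM}, and uniruledness is preserved under specialization \cite[IV.1.8]{Ko}.
\end{proof}

\section{A net of surfaces attached to a plane cubic}

From now on, $f$ is very general. For $c\in\Pb^2$, put
$$c(x,y,z):=\sum_kc_kx_ky_kz_k\,.$$
This form defines a divisor $\widetilde D_c\subset C^3$ and a divisor $D_c$ in the symmetric cube $C^{(3)}$. The base points of either net are the triples having one point on each side. The three functions $x_ky_kz_k$ are local coordinates there. Hence every member is smooth at the base points, and the general member is smooth.

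For $\alpha$ on the line $\alpha_1+\alpha_2+\alpha_3=0$, consider the differential $\eta_\alpha:=\sum\alpha_k\,d\log x_k$ on $C$. These logarithmic differentials form a pencil of degree nine without base points. For general $\alpha$, let $x^{(1)},\ldots,x^{(9)}\in C\cap G$ be the zeroes of $\eta_\alpha$, viewed as local functions of $\alpha$.

\begin{lem}\label{relations}
Suppose that $\alpha^m\prod_i(x^{(i)})^{n_i}\in G$ is independent of $\alpha$, for integers $m,n_1,\ldots,n_9$. Then $n_1=\cdots=n_9$.
\end{lem}

\begin{proof}
As $f$ is very general, the relation persists when $f$ varies. So the relations are permuted by the monodromy in $(f,\alpha)$. Prescribing two zeroes of $\eta_\alpha$ means prescribing two points of $C$ with their tangents. These are four independent linear conditions on $f$. Hence the monodromy is doubly transitive, and its representation on $\{\sum n_i=0\}$ is irreducible. If the $n_i$ were not all equal then it would follow that every $x^{(i)}/x^{(j)}$ is independent of $\alpha$. But $C$ is not invariant under any non-trivial translation of $G$.
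\end{proof}

\begin{prop}\label{net}
{\rm i)} For every $c\in G$, the singular locus of $\widetilde D_c$ is finite.

\noindent
{\rm ii)} For all but finitely many $c\in\Pb^2$, the surface $D_c$ is smooth or has one node as its only singularity.
\end{prop}

\begin{proof}
\emph{First step.} Triples that meet the sides.

\noindent
Let $c\in G$. A point of the divisor that meets two sides is a base point. So consider a triple meeting only the side $x_3=0$. Note that $d\log(x_1/x_2)$ does not vanish at the points of $C$ on this side. If two entries lie on the side then moving one of them shows that the divisor is smooth. If exactly one does, and the triple is singular, then the other two are zeroes of $d\log(x_1/x_2)$. This leaves finitely many triples, each of which is singular for only one $c$.

The general member having $c_3=0$ is smooth. Indeed, at a base point of this pencil, one of the first two sides contains exactly one entry, and we may move that entry. Elsewhere, Bertini's theorem applies.\smallskip

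\noindent
\emph{Second step.} Triples in $G$.

\noindent
Put $\alpha:=cxyz$. On the divisor, $\sum\alpha_k=0$, and the differential of the equation is $\eta_\alpha(x)+\eta_\alpha(y)+\eta_\alpha(z)$. Thus $(x,y,z)$ is singular on $\widetilde D_c$ if and only if $x$, $y$, and $z$ are zeroes of $\eta_\alpha$. Likewise, $x+y+z$ is singular on $D_c$ if and only if it is contained in the divisor of zeroes of $\eta_\alpha$.

In both cases, the pairs consisting of $c$ and a singular point form a curve that is quasi-finite and flat over the $\alpha$-line. By Lemma~\ref{relations}, $c=\alpha/xyz$ is non-constant on each component. This proves i). The curve for $D_c$ is generically reduced, so its map to the $c$-plane is generically unramified. Its fibers are the singular schemes. Hence, for all but finitely many $c$, the singular points are nodes.

Finally, suppose that there are two nodes for all $c$ on some curve. Differentiating the equation along this curve gives $\sum\dot c_kx_ky_kz_k=0$. Together with $c(x,y,z)=0$, this determines $xyz\in G$. So the two nodes have the same product and the same non-constant $\alpha$, in contradiction to Lemma~\ref{relations}.
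\end{proof}

\begin{coro}\label{V}
A smooth $D_c$ has Euler characteristic $12$. Up to constant summands, the local system $H^*(D_c,\bbF_2)$ is an absolutely irreducible local system $V$ of rank $12$. Its monodromy around a curve of nodal members is non-trivial.
\end{coro}

\begin{proof}
For general $c$, the surface $\widetilde D_c$ has Euler characteristic $\widetilde D_c^3=162$. The fixed locus of a transposition is a curve of self-intersection $36$ in $C^2$, and that of a $3$-cycle consists of nine points. So $e(D_c)=(162-3\cdot36+2\cdot9)/6=12$. By the Lefschetz hyperplane theorem, $b_1=2$, $b_2=14$, and there is no torsion.

The variety $C^{(3)}$ is a $\Pb^2$-bundle over $C$. A basis of $H^2(C^{(3)},\bbZ)$ is given by a fiber $F$ and the class $h$ of $x+C^{(2)}$, and $h^3=h^2F=1$. The divisor $D_c$ has class $3h$ and is a hyperplane section in the Chow embedding. The intersection form of $D_c$ on $\langle h,F\rangle$ has determinant $-9$. Hence the orthogonal complement, which is the vanishing lattice, has a non-degenerate reduction $V$ modulo $2$.

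By Proposition~\ref{net}, a general line in the net is a Lefschetz pencil. Its vanishing cycles span $V$ and are conjugate to each other \cite{La}. A non-zero invariant subspace of $V\otimes\overline\bbF_2$ pairs non-trivially with one of them. By the Picard--Lefschetz formula, it contains that one and hence all. The same formula gives the last assertion.
\end{proof}

\section{Two variations of Hodge structure}\label{sec_VHS}

\begin{nota}
For $n=2,3$ and $c\in G$, let $Z_{n,c}$ be the affine variety
\begin{equation}\label{eq_Z}
w^2=c_1c_2c_3\cdot c(x^1,\ldots,x^n)\,f(x^1)\cdots f(x^n)\neq0\,,
\end{equation}
where $c(x^1,\ldots,x^n):=\sum_kc_kx^1_k\cdots x^n_k$. It is an \'etale double cover of an open subset $Y_{n,c}\subset(\Pb^2)^n$. Let $\chi$ be the associated local system of rank one. The group $\frS_n\times\{\pm1\}$ acts by permuting the points and changing the sign of $w$. Let $\eps$ be the character that is non-trivial on both factors, and put
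$$\calE_q:=H^4(Z_{2,q})^\eps=H^4(Y_{2,q},\chi)^{\sgn},\qquad \calK_c:=H^6(Z_{3,c})^\eps=H^6(Y_{3,c},\chi)^{\sgn}.$$
These form local systems $\calE$ and $\calK$ over dense open subsets of $G$.
\end{nota}

\begin{lem}\label{clean}
{\rm i)} For every $c\in G$, the divisor $(\Pb^2)^3\setminus Y_{3,c}$ has normal crossings outside the singular points of $\widetilde D_c$ and six nodes.

\noindent
{\rm ii)} Let $c$ be general and $n=2,3$. With coefficients in $\bbQ$, or in $\bbZ_l$ for an odd prime $l$, one has $H^i_c(Y_{n,c},\chi)=H^i(Y_{n,c},\chi)$. This group vanishes for $i\neq2n$ and is free with a perfect pairing for $i=2n$. In particular, $\calE$ and $\calK$ are polarizable variations of pure Hodge structure.
\end{lem}

\begin{proof}
i) We look for singular points of $c(x,y,z)=0$ on products of copies of $\Pb^2$ and $C$. Suppose that the third factor is $\Pb^2$. Then $xy=0$, so one of the two points, say $y$, is a vertex. Thus $y\notin C$, and $xz=0$. If the first factor is $\Pb^2$ then $x$, $y$, and $z$ are the three vertices, and we find six nodes. If it is $C$ then $y=z$ and $x$ lies on the opposite side. The equation then has a simple zero in $x$.

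ii) For $n=2$ and general $c$, the boundary has normal crossings everywhere. The monodromy of $\chi$ around each component is $-1$. So its full direct image to $(\Pb^2)^n$ has zero stalks at all normal crossing points of the boundary. The same holds at the six nodes, as the monodromy of a quadratic singularity in six variables is trivial on the cohomology of the Milnor fiber. Now use that $Y_{n,c}$ is affine, together with Poincar\'e duality.
\end{proof}

\begin{prop}\label{hodge}
One has $F^3\calE=0$, $F^5\calK=0$, and $\dim F^4\calK_c\leq1$.
\end{prop}

\begin{proof}
Replace $c$ by a general symmetric multilinear form, so that the boundary $D$ has normal crossings. It suffices to prove the bounds in this case. Indeed, the specialization map from $H_c^{2n}$ of the special fiber to the limit mixed Hodge structure preserves cup products, and is therefore injective by Lemma~\ref{clean}.

Let $\Theta$ be the bundle of vector fields logarithmic along $D$ and ${\bf1}:=(1,\ldots,1)$. Then
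$$\mathrm{Gr}_F^{2n-k}H^{2n}(Y_{n,c},\chi)=H^k\big(\Omega^{2n-k}(\log D)\otimes\calO(-2\cdot{\bf1})\big)=H^k\big(\Lambda^k\Theta\otimes\calO(-{\bf1})\big).$$
A logarithmic vector field has a unique lift to $(\bbC^3)^n$ that kills all the $f(x^i)$. This gives an exact sequence $0\to\Theta\to A\to A'\to0$, for
$$A:=\calO\oplus\bigoplus_i\calO(e_i)^3,\qquad A':=\calO({\bf1})\oplus\bigoplus_i\calO(3e_i)\,.$$
Here $(a,v)$ is sent to $(ac+v(c),v(f(x^1)),\ldots,v(f(x^n)))$. Hence $\Lambda^k\Theta$ is resolved by
$$\Lambda^kA\to\Lambda^{k-1}A\otimes A'\to\cdots\to\Sym^kA'\,.$$
After twisting by $\calO(-{\bf1})$, no term has higher cohomology. So the graded piece above is an $\frS_n$-equivariant quotient of $H^0(\Sym^kA'\otimes\calO(-{\bf1}))$.

This space is zero for $k=0$ and the trivial representation for $k=1$. For $n=3$ and $k=2$, it is $(\bbC^3)^{\otimes3}\oplus\bigoplus_iH^0(\calO(3e_i))$, which contains the sign representation exactly once.
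\end{proof}

\begin{prop}\label{mod2}
For every $c\in G$, the Euler characteristic of $H^*_c(Z_{3,c})^\eps$ is $e(D_c)$. The local system $\calK$ has rank $12$, and the reduction modulo $2$ of any invariant lattice is $V$. In particular, $\calK$ is absolutely irreducible.
\end{prop}

\begin{proof}
We compute with alternating sums of cohomology groups. The computation is valid for dimensions at each $c\in G$, and for local systems over a dense open subset.

A point of $Y_{3,c}$ with non-trivial stabilizer is fixed by a transposition. Such points do not contribute to the sign part. So $H_c^*(Y_{3,c},\chi)^{\sgn}$ and $H_c^*(Y_{3,c})^{\sgn}$ are the cohomology of the quotient of the free locus, with coefficients in $\chi\otimes\sgn$ and $\sgn$. These integral local systems agree modulo $2$. Hence the two alternating sums have the same reduction modulo $2$.

Let $R_k\subset C^k\times(\Pb^2)^{3-k}$ be the open set given by $c(x,y,z)\neq0$. Inclusion and exclusion yield
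$$[H_c^*(Y_{3,c})^{\sgn}]=\sum_{k=0}^3(-1)^k\,[H^*_c(R_k)^{1\boxtimes\sgn}]\,,$$
where $1\boxtimes\sgn$ is a character of $\frS_k\times\frS_{3-k}$. For $k\leq2$, the variety $R_k$ is a bundle of affine planes over $\{(x,y)\mid xy\neq0\}$, which does not depend on $c$. So these three terms are constant. Their dimensions, computed from the fixed loci, are $(3-3\cdot3+2\cdot3)/6=0$, $(-9+9)/2=0$, and $(0+0)/2=0$. The last term is $[H^*(D_c)]-[H^*(C^{(3)})]$, and $e(C^{(3)})=0$.

This proves the first assertion. It also shows that the reduction of $\calK$ differs from $V$ by a constant virtual representation of dimension zero.
\end{proof}

\begin{prop}\label{lattice}
After the cup product is scaled by a positive rational number, $\calK$ contains an invariant even unimodular lattice.
\end{prop}

\begin{proof}
Let $L$ be the lattice of integral classes in $H^6(Y_{3,c},\chi)^{\sgn}$. We show that, at each prime $l$, the dual lattice is a multiple of $L$. For $l\geq5$, they agree by Lemma~\ref{clean}. For $l=2$, any two invariant lattices are proportional, as $L/2L$ is irreducible.

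For $l=3$, put $H:=H^6_c(Y_{3,c},\chi\otimes\bbZ_3)\otimes\sgn$. The small diagonal of $Y_{3,c}$ is the complement in $\Pb^2$ of two transversal smooth cubics. Its cohomology with compact supports and coefficients in $\chi\otimes\bbZ_3$ is a free module in degree two, on which $\frS_3$ acts trivially. Outside the small diagonal, all stabilizers have order at most two, so that locus has no Tate cohomology. Consequently, $\widehat H^i(\frS_3,H)$ is a sum of copies of $\widehat H^{i+4}(\frS_3,\bbZ_3\otimes\sgn)$. This vanishes unless $i\equiv2\pmod4$. Taking $i=-1,0$, we see that the norm map from the coinvariants of $H$ to its invariants is bijective. As $H$ is self-dual, the coinvariants are dual to the invariants $L\otimes\bbZ_3$. So the pairing on $L\otimes\bbZ_3$ is $6$ times a perfect one.

We may therefore scale the pairing such that $L$ is unimodular. Then $a\mapsto\langle a,a\rangle$ is an invariant linear form on $L/2L\cong V$, and hence zero.
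\end{proof}

Let $\pi\colon\calZ\to G$ be the total space of the $Z_{3,c}$, a smooth variety of dimension eight. For $U\subseteq G$ dense and open, write $\calZ_U:=\pi^{-1}(U)$.

\begin{prop}\label{kernel}
Every simple subquotient of the mixed Hodge structure
$$\ker\big(H^8(\calZ)^\eps\to H^8(\calZ_U)^\eps\big)$$
has dimension at most $12$.
\end{prop}

\begin{proof}
Put $\Delta:=G\setminus U$ and $R^i:=(R^i\pi_!\bbQ)^\eps$. The kernel is a quotient of the dual of $H^8_c(\pi^{-1}\Delta)^\eps$.

As $\pi$ is smooth and affine, $R^i=0$ for $i<6$. Further, $R^i=0$ for $i\geq8$. Indeed, let $j$ be the inclusion of $Y_{3,c}$ into $(\Pb^2)^3$. By Lemma~\ref{clean} and Proposition~\ref{net}.i), the perverse sheaves $j_!\chi[6]$ and $Rj_*\chi[6]$ agree outside a finite set. So $H^i_c(Y_{3,c},\chi)$ injects into $H^i(Y_{3,c},\chi)=0$ for $i\geq8$.

By Artin's theorem \cite[4.1.2]{BBD}, $R\pi_!\bbQ[8]$ lies in non-negative perverse degrees. So, at a general point $c$ of a curve in $\Delta$, the stalk $R^6_c$ injects into the invariants of $\calK$ under the local monodromy. If $D_c$ is smooth then $e(D_c)=12$. Otherwise, $e(D_c)=11$, and the local monodromy is non-trivial by Corollary~\ref{V} and Proposition~\ref{mod2}. In both cases,
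$$\dim R^6_c\leq e(D_c)=\dim R^6_c-\dim R^7_c\,,$$
so that $R^7_c=0$.

Choose small disjoint open subsets $\Delta_j$ of the curves in $\Delta$. As $R^8=0$, the group $H^8_c(\pi^{-1}\Delta)^\eps$ is a quotient of the sum of the $H^8_c(\pi^{-1}\Delta_j)^\eps=H^2_c(\Delta_j,R^6)$. Each of these has dimension at most $12$.
\end{proof}

\section{An auxiliary family of $K3$ surfaces}

In this section, we use $u:=c^{-1}$ as the coordinate on the base $U\subset G$ of $\calK$. We shall work with homogeneous coordinates $u\in(\bbC^*)^3$.

\begin{ttt}\label{sigma}
\emph{A family of surfaces.}\quad
By Proposition~\ref{hodge}, $\calE$ consists of Hodge classes, so its monodromy is finite. The fourfold $Z_{2,q}$ is uniruled, since it is fibered in double planes branched over quartics. By Lemma~\ref{I}, the image of $\calE_q=H^4_c(Z_{2,q})^\eps$ in $H^4(\overline Z_{2,q})$ is algebraic.

Choose a surface $B$, possibly disconnected, that is finite and \'etale over a dense open subset of $\{q\in(\bbC^*)^3\mid q_1q_2q_3=1\}$, together with a flat section $e$ of $\calE$ over $B$. We require that the $e_b$, for $b$ above $q$, span $\calE_q$. By Remark~\ref{spread}, $e$ is represented by a family of cycles over $B$. Put
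$$\Sigma_u:=\Big\{(b,v)\Bigm|v^2=\frac{f(uq)}{u_1u_2u_3}\neq0\Big\},\qquad q=q(b)\,.$$
The pull-back to $\Sigma_u$ of the family of the $Z_{2,q}$ has an \'etale map to $Z_{3,c}$, given by
$$(b,v;\,y,z,w)\mapsto(uq,y,z,vw)\,.$$
Pulling back along this map, intersecting with the cycles, and pushing forward to the base defines an algebraic correspondence between the compactifications,
$$\rho_u\colon H^6(\overline Z_{3,c})\to H^2(\overline\Sigma_u)\,.$$
We regard $\calK_c=H^6_c(Z_{3,c})^\eps$ as a subspace of the left hand side. By Lemma~\ref{clean} and the Leray spectral sequence, a class in $\calK_c$ pulls back to $H^2(\Sigma_u,\calE)$. Pairing with $e$ gives the restriction to $\Sigma_u$ of its image under $\rho_u$.
\end{ttt}

Let $\Omega_x:=x_1dx_2dx_3+x_2dx_3dx_1+x_3dx_1dx_2$. On $Z_{2,q}$ and $Z_{3,c}$, consider the forms
$$\varphi_k(q):=\frac{(y\times z)_k\,\Omega_y\Omega_z}{q(y,z)^2\,w}\quad(k=1,2,3),\qquad\omega_u:=(c_1c_2c_3)^2\,\frac{\det(x,y,z)\,\Omega_x\Omega_y\Omega_z}{c(x,y,z)^2\,w}\,,$$
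where $\times$ is the vector product. They define classes in $\calE_q\otimes\bbC$ and $\calK_c\otimes\bbC$. The form $\omega_u$ is homogeneous of degree $-2$ in $u$.

\begin{lem}\label{indep}
For general $q$, the classes of $\varphi_1(q)$, $\varphi_2(q)$, and $\varphi_3(q)$ are linearly independent.
\end{lem}

\begin{proof}
This is a Zariski open condition on $(f,q)$. Take $f=f_0+\tau f_1$, where $f_0$ is a general product of three linear forms, $f_1$ is general, and $\tau$ is small. Near each node $p_i$ of $f_0$, the double cover branched over $f$ has a vanishing sphere $\sigma_i$. Its class is anti-invariant, so it may be moved off the ramification curve. The integral of $\Omega_y/\sqrt{f(y)}$ over $\sigma_i$ is asymptotic to a non-zero multiple of $\sqrt\tau$. Hence, for $i\neq j$,
$$\int_{\sigma_i\times\sigma_j}(\varphi_1,\varphi_2,\varphi_3)=\kappa_{ij}\,\tau\,(p_i\times p_j+o(1)),\qquad\kappa_{ij}\neq0\,.$$
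The three vectors $p_i\times p_j$ are linearly independent.
\end{proof}

\begin{prop}\label{norm}
The class of $\omega_u$ spans $F^4\calK_c$, and $\rho_u(\omega_u)\neq0$. There is a constant $\kappa>0$ such that, for $u$ on the unit sphere and above $U$, the Hodge norm satisfies
$$|u_1u_2u_3|\cdot\|\omega_u\|^2\geq\kappa\,.$$
\end{prop}

\begin{proof}
\emph{First step.} The Hodge filtration.

\noindent
Blow up the six nodes, so that the boundary has normal crossings. The form $\omega_u$ has no poles along the exceptional divisors. Indeed, the volume form vanishes there to order five, as does $c(x,y,z)^2w$. Apart from the factor $c(x,y,z)^{-2}$, the form is logarithmic. Let $\calM$ be the mixed Hodge module on the blow-up that is the full direct image of $\chi$. Its Hodge filtration is the filtration by the total order of the poles \cite[II.3.13]{DeE}, \cite{Sa}. So $\omega_u$ is a global section of $F_2\calM\otimes\Omega^6$, and its class lies in $F^4$.\smallskip

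\noindent
\emph{Second step.} Integration along the fibers.

\noindent
Substitute $x=uq$, so that $\Omega_x=u_1u_2u_3\Omega_q$. Then the restriction of $\rho_u(\omega_u)$ to $\Sigma_u$ is represented, up to a fixed non-zero factor, by the $2$-form
\begin{equation}\label{eq_theta}
\theta_u=\frac{u_1\psi_1+u_2\psi_2+u_3\psi_3}{\sqrt{u_1u_2u_3\,f(uq)}}\;\Omega_q\,,\qquad\psi_k(b):=q_k\,\langle\varphi_k(q),e_b\rangle\,.
\end{equation}
We claim that $\theta_u$ is holomorphic on $\overline\Sigma_u$.

Take the direct image of $\calM$ under the projection to the $x$-plane. By the construction of the filtered direct image \cite{Sa}, the relative class of $\omega_u$ is a global section of that step of the Hodge filtration which, on an open subset, is $F^2R^4\otimes\Omega^2$. On this open subset, project to the summand of $R^4$ that is alternating in $y$ and $z$. It is a quadratic twist of $\calE$. We obtain a global section of the same step for the full direct image of this summand. As $F^3\calE=0$, that step is the first non-zero one, and its sections are the logarithmic forms. So $\theta_u$ is logarithmic.

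Logarithmic forms inject into cohomology \cite[II, 3.2.13]{DeH}. The class of $\theta_u$ is that of the holomorphic form $\rho_u(\omega_u)$. Hence the two forms agree.\smallskip

\noindent
\emph{Third step.} The estimate.

\noindent
By Lemma~\ref{indep}, the functions $\psi_1,\psi_2,\psi_3$ on $B$ are linearly independent. So $\theta_u\neq0$, and $\omega_u$ spans $F^4$ by Proposition~\ref{hodge}. As $\calK$ is absolutely irreducible, the pull-back of the intersection form under $\rho_u$ is a constant multiple of the polarization. So $\|\omega_u\|^2$ is a constant multiple of $\int\theta_u\wedge\overline\theta_u$. Integrate \eqref{eq_theta} over a compact subset of $B$ that contains a ball in each component. There, $|f(uq)|$ is bounded above, and the integral of $|\sum u_k\psi_k|^2$ is a positive definite hermitian form in $u$.
\end{proof}

Thus $\calK$ has Hodge numbers $(1,10,1)$. Being an invariant form, the cup product is proportional to the polarization. Up to sign, the lattice of Proposition~\ref{lattice} is therefore isometric to $\Lambda$, and we may evaluate the modular forms $t_k$ at $\omega_u$.

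\begin{coro}\label{poly}
One has $t_k(\omega_u)=(u_1u_2u_3)^{k/2}a_k(u)$, for a ternary form $a_k$ of degree $k/2$.
\end{coro}

\begin{proof}
All $k$ are even. The equation defines $a_k$ as a holomorphic function on the complement of a hypersurface in $\bbC^3$, homogeneous of degree $2k-3k/2$. By \eqref{eq_growth} and Proposition~\ref{norm}, it grows at most logarithmically on discs transversal to this hypersurface. So it extends to $\bbC^3$.
\end{proof}

\begin{nota}
For a cubic form $g(u)$, let $W_g$ be the fourfold \eqref{eq_W} with $t_k=g^{k/2}a_k$. It is uniruled by Lemma~\ref{uniruled}.

Let $\calS\to U$ be the smooth family of $K3$ surfaces $S_u$ obtained for $g=u_1u_2u_3$. Let $\calT\subset R^2$ be the anti-invariant part under $\eta\mapsto-\eta$. As $\calK$ is irreducible, its very general fiber contains no Hodge classes. So the isometry in Theorem~\ref{weier} is unique there, and its source is $\calT_u$. We obtain an isomorphism $\calT\cong\calK$ of variations of Hodge structure. For arbitrary $g$, the fourfold $W_g$ is birational to the quadratic twist of $\calS$ by $g/u_1u_2u_3$.
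\end{nota}

\begin{theo}[The link]\label{link}
There is an algebraic cycle on $\calS\times_U\overline\calZ$ that induces an isomorphism $\calT\to\calK$ on the fibers.
\end{theo}

\begin{proof}
Let $\iota_u\colon\calT_u\cong\calK_c\to H^2(\overline\Sigma_u)$ be the composition with $\rho_u$. The main point is to show that $\iota_u$ is algebraic.\smallskip

\noindent
\emph{First step.} A Hodge class on a sixfold.

\noindent
Take $U$ affine, and put $O:=\{(u,b)\in U\times B\mid f(uq)\neq0\}$. The $\Sigma_u$ form an \'etale double cover $\Sigma\to O$. Let $M$ be the quotient of $\calS\times_U\Sigma$ by $(\eta,v)\mapsto(-\eta,-v)$. It is a family of $K3$ surfaces over $O$. Its anti-invariant cohomology under $\eta\mapsto-\eta$ is
$$H^4(M)^-=H^2(O,\calN)\,,$$
where $\calN$ is the twist of $\calT$ by $\Sigma$.

The $\iota_u$ form a flat family of Hodge classes in $\calT_u\otimes H^2(\overline\Sigma_u)$, anti-invariant under each of the two involutions. By the theorem of the fixed part \cite[II, 4.1.1]{DeH} and semisimplicity, they come from a Hodge class $\zeta\in H^4(\overline M)^-$.\smallskip

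\noindent
\emph{Second step.} The other projection.

\noindent
The fiber of $M$ over $b\in B$ is birational to $W_g$, for $g(u)=f(uq)$. So it is uniruled, and the restriction of $\zeta$ to it is algebraic. By Remark~\ref{spread}, there is an algebraic class $\zeta'\in H^4(\overline M)^-$ such that $\zeta-\zeta'$ vanishes on the general fiber over each component of $B$.\smallskip

\noindent
\emph{Third step.} A vanishing statement.

\noindent
The fiber $O_b$ is the complement in $U$ of the translate $C':=q^{-1}C$. For general $q$, the curve $C'$ meets $\Pb^2\setminus U$ transversally in smooth points. The monodromy of $\calN$ around $C'$ is $-1$. So the full direct image $Rj_*\calN$ on $\Pb^2$ has zero stalks along $C'$. As $Rj_*\calN[2]$ is perverse and $\Pb^2\setminus C'$ is affine,
$$H^i(O_b,\calN)=H^i_c(\Pb^2\setminus C',Rj_*\calN)=0\qquad\text{for }i\leq1\,.$$
After shrinking $B$, the Leray spectral sequence for $O\to B$ therefore shows that $\zeta=\zeta'$ in $H^2(O,\calN)$.\smallskip

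\noindent
\emph{Fourth step.} Conclusion.

\noindent
Restrict to the fiber over a very general $u$. Then $\iota_u$ agrees with an algebraic correspondence, up to a morphism from $\calT_u$ to the span of the boundary curves of $\overline\Sigma_u$. Such a morphism is zero. So $\iota_u$ is algebraic.

Compose $\iota_u$ with the transpose of $\rho_u$, project to the $\eps$-part, and restrict to $Z_{3,c}$. This is a morphism of local systems $\calT\to\calK$. It is non-zero, because $\int\theta_u\wedge\overline\theta_u\neq0$. Hence it is an isomorphism. It remains to spread out the cycle and to average as in Remark~\ref{spread}, which does not change this morphism.
\end{proof}

\section{The proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{coniveau}]
The assertion on the Picard rank is Proposition~\ref{forms}.i). By Lemmas~\ref{I} and~\ref{family}.ii), it suffices to show $\Lambda^3T_f\subseteq I^6(X_f^3)$ for very general $f$. Let $J\subseteq W_8H^8(\calZ)^\eps$ be the image of $I^8(\overline\calZ)^\eps$, where $W$ denotes the weight filtration.\smallskip

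\noindent
\emph{First step.} $J$ is large.

\noindent
The cycle of Theorem~\ref{link} induces an isomorphism of mixed Hodge structures
$$H^4(\calS)^-=H^2(U,\calT)\longrightarrow H^2(U,\calK)=H^8(\calZ_U)^\eps\,.$$
The part of lowest weight on the left comes from $H^4(\overline\calS)$. This equals $I^4(\overline\calS)$, since $\calS$ is uniruled. Applying the closure of the cycle, we find that $J$ maps onto $W_8H^8(\calZ_U)^\eps$. By Proposition~\ref{kernel}, all simple constituents of $W_8H^8(\calZ)^\eps/J$ have dimension at most $12$.\smallskip

\noindent
\emph{Second step.} A change of variables.

\noindent
Let $\calZ'\subset\calZ$ be the open subset where $x,y,z\in G$, and put $p:=cxyz$. Equation~\eqref{eq_Z} becomes
$$w^2=p_1p_2p_3(p_1+p_2+p_3)\cdot\frac{f(x)}{x_1x_2x_3}\cdot\frac{f(y)}{y_1y_2y_3}\cdot\frac{f(z)}{z_1z_2z_3}\,.$$
Let $P$ be the minimal resolution of the double plane branched over the four lines $p_1p_2p_3(p_1+p_2+p_3)=0$. Then $\calZ'$ is the quotient of an open subset of $X_f^3\times P$ by the even sign changes. This subset is the product of the parts above the complements of the branch curves, and removing the rest does not change the anti-invariant cohomology of a factor. Hence
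$$H^8(\calZ')^\eps=\Lambda^3T_f\otimes H^2(P)^-\,.$$
The complement of four general lines has Euler characteristic $1$, and $P$ is rational. So $H^2(P)^-$ is spanned by a single divisor class $\gamma$, and $\gamma^2\neq0$.\smallskip

\noindent
\emph{Third step.} Conclusion.

\noindent
The group $H^8(\calZ')^\eps$ is pure of weight $8$, so it is a quotient of $W_8H^8(\calZ)^\eps$. It is simple of dimension $84$ by Lemma~\ref{family}.i). By the first step, $J$ maps onto it. Pull back $I^8(\overline\calZ)^\eps$ under the rational map $X_f^3\times P\dashrightarrow\overline\calZ$, and project to $\Lambda^3T_f\otimes\gamma$ using the involutions and permutations. The image is all of $\Lambda^3T_f\otimes\gamma$. Contracting with $\gamma$ gives $\Lambda^3T_f\subseteq I^6(X_f^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In i) and iii), $\dim_\bbQ T$ is $6$ or $9$. As $E\neq\bbQ$ and $\dim_ET\geq3$, we have $\dim_ET=3$. Theorem~\ref{coniveau} and Proposition~\ref{reduction} apply.

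For the existence assertion in iii), take a space $V$ as in Proposition~\ref{forms}.ii) below. The periods in $V\otimes_{E,\sigma}\bbC$ form a one-dimensional domain. The very general one defines a simple Hodge structure on $\Tr V\cong Q$ that has endomorphism field $E$ \cite[Section~3]{Ge}. By the surjectivity of the period map, it belongs to a $K3$ surface. Distinct quaternion algebras that are not conjugate under an automorphism of $E$ give non-isomorphic Hodge groups.

For ii), we have to show that $E$ is algebraic. This is clear if $E=\bbQ$, and the CM case is in \cite{Bu,Hu}. If $\dim_\bbQ T\leq7$ then real multiplication forces $\dim_\bbQ T=6$, which is covered by i).
\end{proof}

\appendix
\section{Quadratic forms}

Let $E$ be totally real. Call a ternary quadratic space $V$ over $E$ \emph{admissible} if it has signature $(2,1)$ at one embedding $\sigma$ and is negative definite at the others. Write $\Tr V$ for its transfer to $\bbQ$. Much more general results on such transfers are in \cite{BGS}.

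\begin{prop}\label{forms}
{\rm i)} Every rational quadratic space $T$ of signature $(2,r)$, for $r\leq4$, embeds into $Q$.

\noindent
{\rm ii)} If $E$ is cubic then there are admissible spaces $V$ such that $\Tr V\cong Q$, having infinitely many different even Clifford algebras.

\noindent
{\rm iii)} If $E$ is quadratic then there are admissible spaces $V$ such that $\Tr V$ contains no isotropic plane, having infinitely many different even Clifford algebras.
\end{prop}

\begin{proof}
i) The space $Q\oplus(-T)$ has signature $(2+r,9)$. If its anisotropic kernel were indefinite then it would have dimension at least $9-r\geq5$, contradicting Meyer's theorem. So the Witt index is $2+r=\dim T$, which implies the claim.

ii) Start with any admissible space. As $9$ is odd, we may scale it by a positive rational number such that its transfer has the determinant of $Q$. The Hasse invariants then differ at an even number of primes. Above each, choose one prime of $E$. There is a ternary space having the same determinant and signatures, whose Hasse invariants are changed exactly at the chosen primes. On the square of the fundamental ideal of the Witt ring, transfer corresponds to corestriction of Clifford invariants, and corestriction preserves local invariants. So the new transfer is isometric to $Q$. Changing the Hasse invariants at two primes above the same rational prime changes the Clifford algebra, but not the transfer.

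iii) Let $p=\mathfrak p\mathfrak p'$ be a split prime. Choose $V$ anisotropic at $\mathfrak p$ and isotropic at $\mathfrak p'$, having determinants $d$ and $-d$ there. Then $\Tr V\otimes\bbQ_p$ is the sum of a hyperbolic plane and $V_{\mathfrak p}\oplus\langle d\rangle$. The latter is the anisotropic quaternary space. Now let $p$ vary.
\end{proof}

\end{document}
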